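\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Pos}{\operatorname{Pos}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\covol}{\operatorname{covol}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\begin{center}
{\LARGE\bf Lelong numbers and rigidity of parabolic\\[2mm]
currents on hyperk\"ahler manifolds}\\[4mm]
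Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $M$ be a hyperk\"ahler manifold, and $\alpha$ a non-zero nef
$(1,1)$-class with vanishing top power. We prove that every positive
closed current in $\alpha$ has zero Lelong numbers, unless $\alpha$ is
proportional to a rational class. No genericity is assumed, and the
exception is necessary. We also prove that $\alpha$ contains only one
positive closed current, unless it lies in a rational isotropic
subspace of $H^2(M,\R)$. The converse holds for subspaces of dimension
at most 2, and in dimension 3 the answer depends only on the monodromy
orbit of the subspace. For K3 surfaces we obtain a complete
classification of rigid parabolic classes.
\end{abstract}

{\scriptsize\tableofcontents}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Hyperk\"ahler manifolds and parabolic classes}

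\begin{definition}
In this paper, a {\bf hyperk\"ahler manifold} is a simply connected
compact K\"ahler manifold $M$ for which $H^{2,0}(M)$ is spanned by a
symplectic form $\Omega$. We write $\dim_\C M=2n$ and $H=H^2(M,\R)$.
\end{definition}

The space $H$ carries the {\bf Bogomolov-Beauville-Fujiki form} $q$.
It is integral, has signature $(3,b_2-3)$, and satisfies
$\int_M x^{2n}=\lambda q(x)^n$ for a constant $\lambda>0$. On
$H^{1,1}(M,\R)$ its signature is $(1,b_2-3)$. A subspace of $H$ is
{\bf rational} if it is spanned by rational vectors, and {\bf isotropic}
if $q$ vanishes on it identically. Isotropic subspaces have dimension
at most 3.

\begin{definition}
A {\bf parabolic class} is a non-zero nef class
$\alpha\in H^{1,1}(M,\R)$ with $q(\alpha)=0$. Its {\bf envelope}
$N_\alpha$ is the smallest rational subspace of $H$ containing
$\alpha$. We call $\alpha$ {\bf rational} if $\dim N_\alpha=1$, and
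{\bf irrational} otherwise. A {\bf current in $\alpha$} always means a
positive closed $(1,1)$-current representing $\alpha$.
\end{definition}

\subsection{Lelong numbers and the SYZ conjecture}

Denote by $\nu(T,x)$ the Lelong number of a current $T$ at $x$. The
{\bf Lelong sets} $\{\nu(T,\cdot)\geq c\}$, $c>0$, are analytic by
Siu's theorem. Verbitsky \cite{V2} studied them for parabolic classes.
He showed that their maximal components are coisotropic, and deduced
that all Lelong numbers vanish when $M$ is generic in a twistor family.
H\"oring, Lazi\'c and Lehn \cite[Theorem 8.2]{HLL} proved that the
components of maximal dimension are coisotropic for an arbitrary
current in a parabolic class.

Both papers were motivated by the SYZ conjecture, which has now been
proved in two independent preprints.

\begin{theorem}[\cite{EM}, \cite{O}]\label{SYZ}
A nef line bundle on a hyperk\"ahler manifold whose first Chern class
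is parabolic is semiample. Thus a rational parabolic class is a
positive multiple of the pullback of an ample class under a Lagrangian
fibration $f:M\to B$ with connected fibres and normal projective base.
\end{theorem}

This says nothing about irrational classes. For these, vanishing of
Lelong numbers was known under extra hypotheses. Besides the generic
case, there are the eigenclasses of hyperbolic automorphisms
(Cantat \cite{C}), classes on the boundary of the ample cone of certain
K3 surfaces (Filip-Tosatti \cite{FT}, Fu-Ouyang \cite{FO}), and, for
$b_2\geq7$, classes orthogonal to no non-zero rational vector
(Sibony-Soldatenkov-Verbitsky \cite[Subsection 1.5]{SSV}). Our main
theorem removes all these hypotheses.

\begin{theorem}\label{A}
Let $\alpha$ be an irrational parabolic class on a hyperk\"ahler
manifold $M$. Then $\nu(T,x)=0$ for every current $T$ in $\alpha$ and
every $x\in M$.
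\end{theorem}

On a generic manifold in the sense of \cite{V2}, all parabolic classes
are irrational, so this contains the vanishing theorem of \cite{V2}.
The proof does not use Theorem \ref{SYZ}. Together, the two theorems
determine the set $\{\nu(T,\cdot)>0\}$ in all cases: for rational
$\alpha$, the sets which occur are exactly the preimages under $f$ of
countable unions of proper subvarieties of $B$
(Proposition \ref{rational}). In particular, the irrationality
assumption cannot be weakened.

\subsection{Rigid parabolic classes}

\begin{definition}
A class is {\bf rigid} if it contains exactly one positive closed
current.
\end{definition}

Sibony, Soldatenkov and Verbitsky \cite{SSV} proved that a parabolic
class orthogonal to no non-zero rational vector is rigid when
$b_2\geq 7$, along with several variants. They asked whether all
irrational parabolic classes are rigid. Fu and Ouyang \cite{FO} found a
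counterexample on a Kummer surface, and asked for a classification.

\begin{theorem}\label{B}
Let $\alpha$ be a parabolic class on a hyperk\"ahler manifold $M$, and
$N=N_\alpha$ its envelope.
\begin{description}
\item[(i)] If $N$ is not isotropic, then $\alpha$ is rigid.
\item[(ii)] If $N$ is isotropic and $\dim N\leq2$, then $\alpha$ is not
rigid.
\item[(iii)] If $N$ is isotropic and $\dim N=3$, then rigidity of
$\alpha$ depends only on the monodromy orbit of $N$, and not on
$\alpha$ or on the complex structure in its deformation class. There
are finitely many such orbits.
\item[(iv)] Let $M$ be a K3 surface, and $N$ as in (iii). The lattice
$N^\perp_\Z/N_\Z$ is either $D_{16}^+(-1)$ or $E_8(-1)^{\oplus2}$. The
class $\alpha$ is rigid in the first case, and not rigid in the second.
\end{description}
\end{theorem}

Part (i) covers the rigidity statements for hyperk\"ahler manifolds in
\cite{SSV}, with no restriction on $b_2$. Theorem \ref{SYZ} enters the
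proof of Theorem \ref{B} only when $\dim N=1$.

The proof rests on a two-sided estimate: the size of the set of
currents in a K\"ahler class is comparable to the squared diameter of
its Ricci-flat metric (Theorem \ref{diam}). Hence a nef class on a
Calabi-Yau manifold is rigid if and only if the nearby Ricci-flat
metrics collapse to a point. In \cite{FO} the ``if'' part is proved in
general, and the ``only if'' part for K3 surfaces.

Two questions are left open. For $n>1$ we do not decide which of the
finitely many orbits in (iii) give rigid classes. We also do not prove
that the currents in Theorem \ref{A} have bounded potentials.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries on hyperk\"ahler manifolds}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Cohomology and the K\"ahler cone}

\begin{theorem}[\cite{V1}]\label{nilp}
If $w\in H^2(M,\C)$ and $q(w)=0$, then $w^{n+1}=0$.
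\end{theorem}

The {\bf positive cone} $\Pos$ is the component of
$\{x\in H^{1,1}(M,\R)\mid q(x)>0\}$ containing the K\"ahler classes.

\begin{theorem}\label{cone}
(i) (\cite{H}) If $M$ has no non-zero rational $(1,1)$-classes, its
K\"ahler cone is $\Pos$.

(ii) (\cite{AV1}, \cite{AV3}) If $b_2\geq5$, there is a set $R$ of
integral $(1,1)$-classes, on which $q$ is negative and bounded, such
that the K\"ahler cone is
$\{x\in\Pos\mid q(x,z)>0\text{ for all }z\in R\}$.
\end{theorem}

Here $R$ consists of the primitive MBM classes of type $(1,1)$, taken
with the appropriate signs.

\begin{lemma}\label{beta}
Let $\alpha$ be an irrational parabolic class, and $K_\alpha\subset H$
the smallest rational Hodge substructure containing it. Then there is a
nef class $\beta\in K_\alpha$ such that $q(\beta)>0$ and $\beta-\alpha$
is nef.
\end{lemma}

\begin{proof}
Write $K=K_\alpha$. Suppose that $\alpha\perp K$. Then $K\cap K^\perp$
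is a rational Hodge substructure containing $\alpha$, so $K$ is
isotropic. Since $q(\Omega,\overline\Omega)>0$, it lies in
$H^{1,1}(M,\R)$, and is therefore a line. This contradicts
irrationality. So $K$ contains a $(1,1)$-class not orthogonal to
$\alpha$. Together with $\alpha$ it spans a hyperbolic plane, and we
can pick $\beta_0\in K\cap\Pos$.

If $b_2\leq4$, this plane is all of $H^{1,1}(M,\R)$, and we take for
$\beta$ the sum of $\alpha$ and a K\"ahler class. Assume $b_2\geq5$,
and fix a K\"ahler class $\omega$. If $z\in R$ and $q(z,\beta_0)<0$,
then $z$ is orthogonal to a point of the compact segment
$[\omega,\beta_0]\subset\Pos$. As $q(z)$ is bounded, there are only
finitely many such $z$. Each of them has $q(z,\alpha)>0$: otherwise the
rational Hodge substructure $z^\perp$ would contain $\alpha$, hence
also $\beta_0$. Therefore $\beta_0+t\alpha$ is nef for large $t$, and
we put $\beta=\beta_0+(t+1)\alpha$.
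\end{proof}

\subsection{Periods of hyperk\"ahler metrics}

Let $\Gr$ be the space of positive 3-dimensional subspaces of $H$. The
{\bf period} of a hyperk\"ahler metric is the span $W\in\Gr$ of the
classes of $\omega_I,\omega_J,\omega_K$. We scale metrics so that
$q(\omega_I)=1$, and consider only metrics in the connected component
determined by $M$. Each unit vector $w\in W$ is the K\"ahler class for
an induced complex structure, in which $\operatorname{Re}\Omega$ and
$\operatorname{Im}\Omega$ span $W\cap w^\perp$. We use the global
Torelli theorem in the following form.

\begin{theorem}[\cite{V3}, \cite{AV2}]\label{torelli}
The period map identifies the space of these metrics, up to isotopy,
with an open set $\Gr^\circ\subset\Gr$. It contains every $W$ which is
orthogonal to no non-zero rational vector. The monodromy group $\Gamma$
has finite index in $O(H^2(M,\Z))$ and preserves $\Gr^\circ$. Metrics
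whose periods lie in the same $\Gamma$-orbit are isometric.
\end{theorem}

\begin{definition}
For $W\in\Gr^\circ$, let $\Delta(W)$ be the squared diameter of the
metric with period $W$. This function is continuous and
$\Gamma$-invariant. For $W\in\Gr$, the {\bf Hodge norm} $\|\cdot\|_W$
is given by $q$ on $W$ and $-q$ on $W^\perp$, these two spaces being
orthogonal. We extend it to exterior powers of $H$. For a rational
subspace $N$, put $\covol_W(N)=\|\xi_N\|_W$, where $\xi_N$ is the
exterior product of a basis of $N_\Z=N\cap H^2(M,\Z)$, and $\xi_0=1$.
\end{definition}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lelong numbers of parabolic currents}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

As in \cite{V2} and \cite{HLL}, we combine Demailly's regularization
with the relation $\alpha^{n+1}=0$. There are two new points. We
measure the dimension of a Lelong set using the class $\beta$ of
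Lemma \ref{beta}, in place of a K\"ahler class. We then turn the
resulting cohomological relation into a \emph{linear} condition on
$\alpha$, defined over $\Q$.

\subsection{Products of nef classes}

Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $m$. We
use the following standard facts.
\begin{description}
\item[(a)] If $x_i,y_i$ are nef and $y_i-x_i$ are pseudoeffective, then
$0\leq\int x_1\cdots x_m\leq\int y_1\cdots y_m$.
\item[(b)] A nef class $\beta$ with $\int\beta^m>0$ is big, that is,
$\beta-c\omega$ is pseudoeffective for some $c>0$ (\cite{DP}).
\item[(c)] If $x_1,\dots,x_{m-2}$ are nef, the form
$(x,y)\mapsto\int xyx_1\cdots x_{m-2}$ on $H^{1,1}(X,\R)$ has at most
one positive eigenvalue. For K\"ahler classes this is the mixed Hodge
index theorem (see \cite{DN}), and the property passes to limits.
\end{description}

\begin{lemma}\label{restr}
Let $\Theta$ be a product of $k$ nef classes, $Z\subset X$ an
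irreducible subvariety, and $g:V\to Z$ a holomorphic surjection from a
connected compact K\"ahler manifold. The following are equivalent:
(1) $g^*\Theta=0$; (2) $\Theta\cup[Z]=0$; (3) $k>\dim Z$ or
$\int_Z\Theta\,\omega^{\dim Z-k}=0$.
\end{lemma}

When these conditions hold, we write $\Theta|_Z=0$.

\begin{proof}
Any two manifolds $V$ are dominated by a third, and surjections of
compact K\"ahler manifolds induce injections in cohomology. So we may
assume that $g$ is a resolution. The implications
(1)$\Rightarrow$(2)$\Rightarrow$(3) are then clear. Assume (3), with
$k\leq\dim Z$. The class $g^*\omega$ is nef and big, so (a) gives
$\int_Vg^*\Theta\,\kappa^{\dim Z-k}=0$ for a K\"ahler class $\kappa$ on
$V$. By weak compactness, $g^*\Theta$ is represented by a positive
closed current. Its mass is zero, which proves (1).
\end{proof}

\subsection{Regularization and the Hodge index theorem}

\begin{definition}
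A {\bf Lelong subvariety} of $T$ is an irreducible subvariety, possibly
a point, contained in one of the Lelong sets of $T$.
\end{definition}

Demailly's regularization theorem (\cite[Proposition 3.7]{D},
\cite[Theorem 3.2]{DP}) provides closed currents $T_j$ with analytic
singularities, cohomologous to $T$, and numbers
$1\geq\epsilon_j\to0$, such that
\begin{equation}\label{reg}
T_j\geq-\epsilon_j\omega,\qquad
\nu(T,x)-\epsilon_j\leq\nu(T_j,x)\leq\nu(T,x)\quad\text{for all }x.
\end{equation}

\begin{proposition}\label{neg}
Let $\alpha,\beta$ be nef classes on $X$, with $\beta$ big and
$\beta-\alpha$ nef. Let $T$ be a current in $\alpha$, and $\Theta$ a
product of $k$ nef classes, $0\leq k<m$. Assume that
$\int_X\Theta\alpha^{m-k}=0$, and that $\Theta\beta|_Z=0$ for all
Lelong subvarieties $Z$ of $T$. Then $\Theta|_Z=0$ for all Lelong
subvarieties $Z$ of $T$.
\end{proposition}

\begin{proof}
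Suppose that $\Theta|_{Z_0}\neq0$, where $\nu(T,\cdot)\geq c_0>0$ on
$Z_0$. Put $l=m-1-k$. We omit pullbacks from the notation.

{\bf Step 1.} Choose a smooth K\"ahler modification $Y\to X$ which is
the blow-up of $Z_0$ over a general point of $Z_0$, and let
$E\subset Y$ be the corresponding prime divisor. Fix a K\"ahler class
$h$ on $Y$ with $h-\alpha-\omega$ nef, and $c>0$ with $\beta-ch$
pseudoeffective. By Lemma \ref{restr}, $\int_E\Theta h^l>0$.

Let $Y_j\to Y$ be a smooth K\"ahler modification resolving the
singularities of $T_j$. The pullback of $T_j+\epsilon_j\omega$ is the
sum of an effective $\R$-divisor $D_j$ and a positive current with
bounded local potentials. Hence the class
\[
A_j=\alpha+\epsilon_j\omega-[D_j]
\]
is nef. By \eqref{reg}, each component of $D_j$ maps onto a Lelong
subvariety of $T$, and the strict transform of $E$ has coefficient at
least $c_0-\epsilon_j$ in $D_j$.

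Since $h-A_j$ is pseudoeffective, (a) bounds all intersection numbers
of $A_j$, $\alpha$, $\beta$, $h$, $\omega$ and the factors of $\Theta$,
uniformly in $j$. Pass to a subsequence along which they all converge.
(Such limits are also used to define movable intersections in
\cite{BDPP}.) In the limiting numbers, we write the symbols $A,D$ in
place of $A_j,[D_j]$. They satisfy $D=\alpha-A$.

{\bf Step 2.} Put $u_i=D\,\Theta A^ih^{l-i}\geq0$ for $0\leq i\leq l$.
Then
\[
u_0\geq c_0\int_E\Theta h^l>0,\qquad
u_l\leq\alpha\,\Theta A^l\leq\int_X\Theta\alpha^{l+1}=0 .
\]
So there is $i$ with $u_{i-1}>0$ and $u_i=0$. On the real vector space
with basis the symbols $A,\alpha,\beta,h$, consider the form
\[
Q(x,y)=x\,y\,\Theta A^{i-1}h^{l-i}.
\]
By (c), it has at most one positive eigenvalue.

By the hypothesis and Lemma \ref{restr}, $\Theta\beta$ vanishes on each
component of $D_j$. Thus $Q(D,\beta)=0$. Since $\beta-\alpha$ is nef,
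$0\leq Q(D,\alpha)\leq Q(D,\beta)=0$. Also $Q(D,A)=u_i=0$, and
therefore $Q(D,D)=0$. On the other hand,
\[
c^{-2}Q(\beta,\beta)\geq Q(h,h)\geq Q(\alpha,h)\geq Q(D,h)=u_{i-1}>0 .
\]
So $Q$ is negative semidefinite on the orthogonal complement of
$\beta$. The vector $D$ lies in this complement and has square zero,
hence it lies in the kernel of $Q$. This contradicts $Q(D,h)>0$.
\end{proof}

\subsection{Irrational classes}

\begin{lemma}\label{linear}
Let $\alpha$ be a parabolic class on a hyperk\"ahler manifold $M$, and
$Z\subsetneq M$ an irreducible subvariety. Let $n\leq d\leq\dim Z$, and
assume that $\alpha^{d-n+1}\cup[Z]=0$. Then $x^d\cup[Z]=0$ for all
$x\in K_\alpha$.
\end{lemma}

\begin{proof}
Put $p=2n-d\geq1$ and
$U=[Z]\cup H^{2(\dim Z-d)}(M,\C)\subset H^{2p}(M,\C)$. For $z\in U$,
consider the polynomial $f_z(x)=\int_Mz\,x^d$ on $H^2(M,\C)$. Its
derivatives of order $j\leq d$ at a point $w$ are multiples of the
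numbers
\begin{equation}\label{deriv}
\int_M z\,w^{d-j}x_1\cdots x_j .
\end{equation}
If $q(w)=0$ and $j<d-n$, these vanish by Theorem \ref{nilp}. The
polynomial $q$ is irreducible, hence
\[
f_z=q^{d-n}g_z ,
\]
where $g_z$ is homogeneous of degree $p$.

For $w=\alpha$, the hypothesis shows that \eqref{deriv} vanishes for
all $j<n$. So $f_z$ vanishes at $\alpha$ to order at least $n$. Since
$q$ vanishes there to order exactly one, $g_z$ vanishes at $\alpha$ to
order at least $n-(d-n)=p$. This is the degree of $g_z$, so
$g_z(\alpha+x)=g_z(x)$ for all $x$. Therefore the directional
derivative $\partial_\alpha g_z$ is identically zero.

Consider the linear subspace
\[
K'=\{w\in H^2(M,\C)\mid \partial_wg_z\equiv0\text{ for all }z\in U\}.
\]
It is defined over $\Q$, because $U$ is spanned by rational classes
$z$, and for these $g_z$ has rational coefficients. Let $t\in U(1)$ act
on $H^{a,b}(M)$ by $t^{a-b}$. This action preserves the cup product,
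the integral, $q$ and $U$, hence it preserves $K'$. So $K'$ is a
rational Hodge substructure containing $\alpha$, and
$K_\alpha\subset K'$.

For $x\in K_\alpha$, Euler's identity gives
$p\,g_z(x)=(\partial_xg_z)(x)=0$. Thus $\int_Mz\,x^d=0$ for all
$z\in U$, and we conclude by Poincar\'e duality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose that $T$ has Lelong subvarieties. Take $\beta\in K_\alpha$ as
in Lemma \ref{beta}; it is big by (b). Let $d\geq0$ be the largest
integer such that $\beta^d|_Z\neq0$ for some Lelong subvariety $Z$, and
put $s=\max(d-n+1,0)$.

We claim that $\alpha^s|_Z=0$ for all Lelong subvarieties. If not, let
$e\geq0$ be the largest integer such that $\Theta=\alpha^s\beta^e$ is
non-zero on some Lelong subvariety. Since $\beta-\alpha$ is nef,
$\beta^{s+e}$ is non-zero on the same subvariety. Hence
$s+e\leq d<2n$, and $e\leq n-1$. By Theorem \ref{nilp},
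\[
\int_M\Theta\,\alpha^{2n-s-e}=\int_M\alpha^{2n-e}\beta^e=0 .
\]
By the choice of $e$, the class $\Theta\beta$ vanishes on all Lelong
subvarieties. Proposition \ref{neg} says that $\Theta$ does too. This
contradiction proves the claim.

The class $1$ vanishes on no subvariety, so $s\geq1$. Thus $d\geq n$
and $s=d-n+1$. Take a Lelong subvariety $Z$ with $\beta^d|_Z\neq0$. By
the claim, Lemma \ref{linear} applies to $Z$ and gives
$\beta^d|_Z=0$, a contradiction.
\end{proof}

\subsection{Rational classes}

\begin{proposition}\label{rational}
Let $\alpha$ be a rational parabolic class, and $f:M\to B$ the
fibration of Theorem \ref{SYZ}. The sets $\{\nu(T,\cdot)>0\}$, for
currents $T$ in $\alpha$, are exactly the sets $f^{-1}(S)$, where $S$
is an at most countable union of proper subvarieties of $B$.
\end{proposition}

\begin{proof}
Embed $B$ in a projective space and write $T=f^*\theta+dd^c\phi$, where
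$\theta$ is a multiple of the Fubini-Study form. By the maximum
principle, $\phi$ is constant (possibly $-\infty$) on each fibre.

Let $\nu(T,x)>0$ and $b=f(x)$. All fibres have dimension $n$
(\cite{M}), so some germ $\Sigma$ of an $n$-dimensional submanifold
meets $f^{-1}(b)$ only at $x$. The germ $f|_\Sigma$ is finite, and it
is onto $(B,b)$ because $B$ is normal. The Nullstellensatz gives
$|y-x|^k\leq C|f(y)-b|$ on $\Sigma$, for some $k$. As
$\phi(y)\leq c\log|y-x|+C$ near $x$ with $c>0$, we obtain
\[
\phi\leq \frac ck\log|f-b|+C'
\]
near the whole fibre. So the Lelong numbers are positive along
$f^{-1}(b)$. We can then take for $S$ the union of the images of the
sets $\{\nu(T,\cdot)\geq1/j\}$.

Conversely, let $S=\bigcup_{j\geq1}S_j$, with repetitions and empty
subvarieties allowed. Homogeneous equations of $S_j$ of a common degree
define a current $T_j$ in $\alpha$ with logarithmic poles exactly along
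$f^{-1}(S_j)$. Take $T=\sum2^{-j}T_j$.
\end{proof}

\begin{corollary}
Every nef class on a hyperk\"ahler manifold contains a positive closed
current with zero Lelong numbers.
\end{corollary}

\begin{proof}
For big classes, take a current with minimal singularities
(\cite[Propositions 3.2, 3.6]{Bou}). For parabolic classes, apply
Theorem \ref{SYZ} or Theorem \ref{A}.
\end{proof}

For parabolic classes, this confirms the hope expressed in
\cite[Subsection 1.5]{SSV}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Positive currents and Ricci-flat metrics}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The diameter of a cohomology class}

Let $X$ be a compact K\"ahler manifold of dimension $m$ with
$c_1(X)=0$. All Ricci-flat K\"ahler forms $\omega$ on $X$ define the
same probability measure $\mu=\omega^m/\int_X\omega^m$.

\begin{definition}[\cite{SSV}]
The {\bf diameter} $\delta(\gamma)$ of a pseudoeffective class $\gamma$
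is the supremum of $\int|u|\,d\mu$, where $\int u\,d\mu=0$ and $dd^cu$
is a difference of two currents in $\gamma$.
\end{definition}

A class is rigid if and only if its diameter is zero. The function
$\delta$ is homogeneous of degree one, and
$\delta(\gamma)\leq\delta(\gamma')$ when $\gamma'-\gamma$ is
pseudoeffective. Together with the $L^1$-compactness of normalized
potentials, this gives
\begin{equation}\label{limit}
\delta(\gamma)=\lim_{t\to0^+}\delta(\gamma+t\kappa)
\quad\text{for any K\"ahler class }\kappa.
\end{equation}

\begin{theorem}\label{diam}
There is a constant $C$, depending only on $m$, such that every
Ricci-flat K\"ahler form $\omega$ on $X$ satisfies
\[
C^{-1}\diam(X,\omega)^2\leq\delta([\omega])\leq C\diam(X,\omega)^2 .
\]
\end{theorem}

The upper bound is the Green function argument of
\cite[Proposition 4.1]{FO}. For the lower bound we combine two familiar
tools, an auxiliary Monge-Amp\`ere equation (cf.\ \cite{FGS}) and the
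Cauchy-Schwarz inequality for energies (cf.\ \cite{BBGZ}).

\begin{proof}
Put $D=\diam(X,\omega)$. Let $G$ be the Green kernel with respect to
$\mu$, with mean zero. Then $G\geq-CD^2$ by \cite[Theorem 3.2]{BM}, so
$\int|G(x,\cdot)|\,d\mu\leq2CD^2$. If $dd^cu$ is a difference of two
currents in $[\omega]$, the Laplacian of $u$ times $\mu$ is a measure
whose total variation is bounded in terms of $m$. Green's formula gives
the upper bound.

For the lower bound, take points $x,y$ at distance $D$, and let $r$ be
the distance from $x$. By the Bishop-Gromov inequality, the balls of
radius $D/4$ around $x$ and $y$ have measure at least $4^{-2m}$. Choose
smooth functions $f_x,f_y$ supported in these balls, with values in
$[0,1/2]$ and with integrals equal to $a=4^{-2m-1}$. Then $f=f_y-f_x$
satisfies $\int f\,d\mu=0$ and $\int rf\,d\mu\geq aD/2$.

By Yau's theorem \cite{Y}, there is a K\"ahler form
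$\omega_\phi=\omega+dd^c\phi$ with $\omega_\phi^m=(1+f)\omega^m$ and
$\int\phi\,d\mu=0$. The positive closed form
\[
S=\frac1{\int_X\omega^m}\sum_{i=0}^{m-1}\omega^i\wedge\omega_\phi^{m-1-i}
\]
satisfies $dd^c\phi\wedge S=f\mu$ and $\int\omega\wedge S=m$. The
function $r$ is 1-Lipschitz, so $dr\wedge d^cr\leq C\omega$ almost
everywhere. Integrating by parts, we get
\begin{align*}
\frac{a^2D^2}4&\leq\Big(\int dr\wedge d^c\phi\wedge S\Big)^2
\leq\int dr\wedge d^cr\wedge S\cdot\int d\phi\wedge d^c\phi\wedge S\\
&\leq Cm\int(-\phi)f\,d\mu\leq Cm\,\delta([\omega]).\qedhere
\end{align*}
\end{proof}

\begin{corollary}
Let $\alpha$ be a nef class on $X$, and $\kappa$ a K\"ahler class. Then
$\alpha$ is rigid if and only if the diameter of the Ricci-flat metric
in $\alpha+t\kappa$ tends to zero as $t\to0^+$. \qed
\end{corollary}

\subsection{The diameter as a function of the period}

We return to a hyperk\"ahler manifold $M$. For $W,W'\in\Gr$, put
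\[
\rho(W,W')=\max_{0\neq\xi\in\Lambda^3H}\|\xi\|_{W'}/\|\xi\|_W .
\]
This function is continuous and $O(H)$-invariant, and
$\rho(W,W'')\leq\rho(W,W')\rho(W',W'')$.

Write $W'$ as the graph of a map $W\to W^\perp$, and take its singular
value decomposition. We obtain orthonormal bases $w_i$ of $W$ and
\[
w_i'=\cosh(s_i)w_i+\sinh(s_i)v_i,\qquad s_i\geq0,\quad i=1,2,3,
\]
of $W'$. Here the $v_i\in W^\perp$ are pairwise orthogonal, with
$q(v_i)=-1$ if $s_i>0$ and $v_i=0$ otherwise. The two Hodge norms
differ by the factors $e^{\mp s_i}$ on the vectors $w_i\pm v_i$, and
agree on the orthogonal complement of these vectors. Hence
$\rho(W,W')=e^{s_1+s_2+s_3}$. In particular, $\rho$ is symmetric.

\begin{proposition}\label{compare}
There is a constant $C$ such that
$\Delta(W')\leq C\rho(W,W')\Delta(W)$ for all $W,W'\in\Gr^\circ$.
\end{proposition}

\begin{proof}
Let $W^i$ be obtained from $W$ by replacing $w_1,\dots,w_i$ with
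$w_1',\dots,w_i'$. Then $W^{i-1}=P_i\oplus\R w_i$ and
$W^i=P_i\oplus\R w_i'$ for a positive plane $P_i$ orthogonal to $w_i$
and $w_i'$. Move the whole configuration by a very general element of
$SO(H)$ close to the identity. Both sides of the inequality are
continuous, so we may assume that no $P_i$ is orthogonal to a non-zero
rational vector. Then all $W^i$ lie in $\Gr^\circ$.

Consider the metric with period $W^{i-1}$, and the induced complex
structure with K\"ahler class $w_i$. By Theorem \ref{cone} (i), the
class $w_i'$ is K\"ahler, and $e^{s_i}w_i-w_i'=\sinh(s_i)(w_i-v_i)$ is
nef. Hence $\delta(w_i')\leq e^{s_i}\delta(w_i)$. The Ricci-flat metric
in $w_i'$ has period $W^i$, so Theorem \ref{diam} gives
$\Delta(W^i)\leq Ce^{s_i}\Delta(W^{i-1})$. Multiply these three
inequalities.
\end{proof}

Let $r\in\{0,1,2,3\}$ be the maximal dimension of a rational isotropic
subspace of $H$.

\begin{proposition}\label{reduction}
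There is a constant $C$ with the following property. For each
$W\in\Gr^\circ$ there is a rational isotropic subspace $N$ of dimension
$r$ with $\Delta(W)\covol_W(N)\leq C$.
\end{proposition}

\begin{proof}
Choose $r$ mutually orthogonal rational hyperbolic planes, with
rational isotropic bases $e_i,f_i$. For $s\in\R^r$, let $a_s$ multiply
$e_i$ by $e^{s_i}$ and $f_i$ by $e^{-s_i}$, and fix the orthogonal
complement of the planes. By reduction theory
(\cite[12.2, 13.1]{B1}), there are a finite set
$F\subset O(H^2(M,\Q))$ and a compact set $\mathcal C\subset\Gr$ such
that every $W$ has the form
\[
W=\gamma\,g\,a_sW',\qquad\gamma\in\Gamma,\ g\in F,\ W'\in\mathcal C .
\]
Enlarging $F$ and $\mathcal C$ by the isometries which exchange $e_i$
and $f_i$, we may assume that all $s_i\geq0$. Put $|s|=\sum s_i$.

The operators $\Lambda^3a_s^{\pm1}$ are diagonal in a fixed basis, with
eigenvalues at most $e^{|s|}$. So $\rho(W_*,ga_sW')\leq Ce^{|s|}$ for a
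fixed $W_*\in\Gr^\circ$, and Proposition \ref{compare} gives
$\Delta(W)\leq Ce^{|s|}$. For
$N=\gamma g\langle e_1,\dots,e_r\rangle$ we have
\[
\covol_W(N)\leq C\|a_s^{-1}(e_1\wedge\dots\wedge e_r)\|_{W'}
\leq C'e^{-|s|}.\qedhere
\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rigidity and isotropic subspaces}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The idea of deriving rigidity from the action of $\Gamma$ comes from
\cite{SSV}, where Ratner's theory is used. We use the estimates of the
previous section instead.

\subsection{The ray of a parabolic class}

Let $\alpha$ be a parabolic class, and $\kappa$ a K\"ahler class. Let
$\alpha'\in\langle\alpha,\kappa\rangle$ be the isotropic vector with
$q(\alpha,\alpha')=1/2$. The class $\omega_s=e^s\alpha+e^{-s}\alpha'$
has square 1, and is K\"ahler for large $s$. Put
\[
W_s=\langle\operatorname{Re}\Omega,\operatorname{Im}\Omega,\omega_s\rangle .
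\]
By Theorem \ref{diam}, $e^{-s}\Delta(W_s)$ is comparable to
$\delta(\alpha+e^{-2s}\alpha')$. The latter tends to $\delta(\alpha)$,
by \eqref{limit} and homogeneity. Therefore
\begin{equation}\label{crit}
\alpha\text{ is not rigid}\iff
\liminf_{s\to\infty}e^{-s}\Delta(W_s)>0 .
\end{equation}
Let $H_0=\langle\alpha,\alpha'\rangle^\perp$. The decomposition
$H=\R\alpha\oplus H_0\oplus\R\alpha'$ is orthogonal for each norm
$\|\cdot\|_{W_s}$. On the three summands, this norm is
$\|\cdot\|_{W_0}$ multiplied by $e^{-s}$, $1$ and $e^s$.

\begin{proof}[Proof of Theorem \ref{B} (i)]
Assume that $\alpha$ is not rigid. By \eqref{crit} and
Proposition \ref{reduction}, for each large $s$ there is a rational
isotropic subspace $N_s$ of dimension $r$ with
$\|\xi_{N_s}\|_{W_s}\leq Ce^{-s}$. In particular, $r>0$. Each
$\xi\in\Lambda^rH$ decomposes as $\xi^++\xi^0+\xi^-$, where
$\xi^+\in\alpha\wedge\Lambda^{r-1}H_0$,
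$\xi^-\in\alpha'\wedge\Lambda^{r-1}H_0$, and
\[
\|\xi\|_{W_s}^2=e^{-2s}\|\xi^+\|_{W_0}^2+\|\xi^0\|_{W_0}^2
+e^{2s}\|\xi^-\|_{W_0}^2 .
\]
Hence $\|\xi_{N_s}\|_{W_0}\leq C$. These vectors are integral, so one
subspace $N$ occurs as $N_s$ for arbitrarily large $s$. Then
$\xi_N^0=\xi_N^-=0$. Thus $\alpha\wedge\xi_N=0$, that is,
$\alpha\in N$. So $N_\alpha\subset N$ is isotropic.
\end{proof}

\begin{corollary}
On a hyperk\"ahler manifold, all but countably many rays of parabolic
classes are rigid. Every irrational parabolic class in the real
N\'eron-Severi space is rigid.
\end{corollary}

\begin{proof}
An isotropic subspace meets $H^{1,1}(M,\R)$ in at most a line.
\end{proof}

\subsection{Wide isotropic subspaces}

Let $N$ be a rational isotropic subspace of dimension $k>0$. For
$W\in\Gr$, let $b(W)$ be the restriction of $\|\cdot\|_W^2$ to $N$, and
let $y(W)$ be the image of $W\cap N^\perp$ in $N^\perp/N$. The latter
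is a positive subspace of dimension $3-k$.

\begin{definition}
The subspace $N$ is {\bf wide} if there is a sequence
$V_j\in\Gr^\circ$ such that $y(V_j)$ is constant, $b(V_j)\to0$, and
$\inf_j\Delta(V_j)\covol_{V_j}(N)>0$.
\end{definition}

This property depends only on the $\Gamma$-orbit of $N$.

\begin{proposition}\label{wide}
A parabolic class contained in a wide subspace $N$ is not rigid.
\end{proposition}

\begin{proof}
Fix a rational decomposition $H=N\oplus L\oplus N'$, where $N'$ is
isotropic and dual to $N$, and $L=(N\oplus N')^\perp\cong N^\perp/N$.
Given a positive definite form $b$ on $N$ and a positive
$(3-k)$-dimensional subspace $y\subset L$, let $W_{b,y}$ be the sum of
$y$ and the graph of $b:N\to N^*=N'$. Its Hodge norm makes $N,L,N'$
orthogonal. It is given by $b$ on $N$ and by $b^{-1}$ on $N'$, and on
$L$ it depends only on $y$.

Let $U\subset O(H)$ be the unipotent group acting trivially on $N$ and
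on $N^\perp/N$. The reflection in any $W\in\Gr$ maps $N$ to an
isotropic complement of $N^\perp$, and $U$ is transitive on such
complements. Hence $W=uW_{b(W),y(W)}$ for some $u\in U$. The group
$\Gamma\cap U$ is cocompact in $U$, and preserves $\Delta$, $b$ and
$y$. After translating $W$ by this group, we may therefore take $u$ in
a fixed compact set.

Let $y,y'$ range over a finite set, and let $b$ be bounded above. Then
\begin{gather*}
\rho(W_{b,y},uW_{b,y})\leq C,\qquad\rho(W_{b,y},W_{b,y'})\leq C,\\
\rho(W_{b,y},W_{b',y})=(\det b/\det b')^{1/2}\quad\text{for }b'\leq b .
\end{gather*}
The first bound holds because $u^{\pm1}-1$ consists of maps $L\to N$,
$N'\to L$ and $N'\to N$, whose norms do not increase when $b$
decreases. The other two follow from the description of the Hodge norm.
By Proposition \ref{compare}, we obtain
\begin{equation}\label{mono}
\Delta(V)\covol_V(N)\leq C\Delta(W)\covol_W(N)
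\end{equation}
for $V,W\in\Gr^\circ$, provided that $b(V)\leq b(W)$, that $b(W)$ is
bounded above, and that $y(V),y(W)$ lie in a fixed finite set.

Now let $\alpha\in N$ be parabolic. The isometry which multiplies
$\alpha$ by $e^s$ and $\alpha'$ by $e^{-s}$, and fixes $H_0$, maps
$W_0$ to $W_s$. Since $\alpha\in N\subset N^\perp\subset\alpha^\perp$,
it preserves $N$ and acts trivially on $N^\perp/N$. So for $s\geq0$,
\begin{equation}\label{ray}
\begin{gathered}
y(W_s)=y(W_0),\qquad b(W_s)\leq b(W_0),\\
\covol_{W_s}(N)=e^{-s}\covol_{W_0}(N).
\end{gathered}
\end{equation}
For each large $s$, choose $j$ with $b(V_j)\leq b(W_s)$, and apply
\eqref{mono} to $V_j$ and $W_s$. We find that $e^{-s}\Delta(W_s)$ is
bounded away from zero, and conclude by \eqref{crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B} (iii)]
There are finitely many $\Gamma$-orbits of rational isotropic subspaces
(\cite[\S15]{B1}). So it suffices to prove that $\alpha$ is non-rigid
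if and only if $N=N_\alpha$ is wide. One implication is
Proposition \ref{wide}.

Assume that $\alpha$ is not rigid. By \eqref{crit} and \eqref{ray},
$\Delta(W_s)\covol_{W_s}(N)$ is bounded away from zero. As $N$ is the
envelope of $\alpha$, the line $\R\alpha$ is dense in the torus
$N/N_\Z$. For any $\epsilon>0$, some segment of this line is
$\epsilon$-dense for the metric $b(W_0)$, hence for all $b(W_s)$,
$s\geq0$. The length of this segment tends to zero. So the diameter of
the torus tends to zero, and $N_\Z$ has bases whose $b(W_s)$-lengths
tend to zero. In other words, $g_s^*b(W_s)\to0$ for some
$g_s\in GL(N_\Z)$.

Let $GL(N)$ act on $N\oplus L\oplus N'$, trivially on $L$ and dually on
$N'$. A subgroup of finite index in $GL(N_\Z)$ then lies in $\Gamma$.
Multiplying $g_s$ on the right by elements of a finite set, we may
assume that $g_s\in\Gamma$. The periods $g_s^{-1}W_s$ show that $N$ is
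wide; the condition on $y$ is empty, since $k=3$.
\end{proof}

For planes, we need a theorem of Li and Tosatti. We write $A\asymp B$
when $A/B$ is bounded above and away from zero.

\begin{theorem}[{\cite[Theorem 1.1 and Section 2]{LT}}]\label{LT}
Let $X_t$ be a smooth polarized family of Calabi-Yau manifolds over a
punctured disc, meromorphic at $0$. Suppose that its essential skeleton
has dimension $e>0$; equivalently, suitably normalized holomorphic
volume forms have squared $L^2$-norm $\asymp|\log|t||^e$ with $e>0$.
Then the Ricci-flat metrics in the class of the polarization satisfy
$\diam(X_t)^2\asymp|\log|t||$ as $t\to0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{B} (ii)]
For $\dim N=1$, apply Theorem \ref{SYZ}. By Proposition \ref{wide}, it
remains to show that every rational isotropic plane $N$ is wide.

{\bf Step 1.} We construct a degeneration of type II attached to $N$.
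The construction is standard; compare \cite{So}. The space $N^\perp/N$
has signature $(1,b_2-5)$, so there is an integral class $h\in N^\perp$
with $q(h)>0$. Let $\mathcal D$ be the Hermitian symmetric domain of
positive planes in $h^\perp$. For very general $P\in\mathcal D$ we have
$P\oplus\R h\in\Gr^\circ$, so $h$ is ample on a deformation of $M$.

Embed this deformation by a high multiple of $h$. Its small polarized
deformations all occur in the Hilbert scheme. After a finite base
change, we obtain a smooth projective family over a quasi-projective
variety $S$, with a dominant period map
$S\to\Gamma'\backslash\mathcal D$. Here $\Gamma'$ is a neat subgroup of
finite index in the stabilizer of $h$ in $\Gamma$. The period map is
algebraic by \cite{B2}.

The plane $N$ defines a one-dimensional boundary stratum of the
Baily-Borel compactification of $\Gamma'\backslash\mathcal D$. Take an
algebraic curve through a point of this stratum whose general point
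lies in the image of $S$, and lift it to $S$ after a finite base
change. This gives a polarized family $M_t$ over a punctured disc,
meromorphic at $0$, whose periods converge to the chosen point. Its
monodromy is unipotent, because $\Gamma'$ is neat. Since the limit lies
in the stratum of $N$, the logarithm $\mathfrak n$ of the monodromy
satisfies $\mathfrak n^2=0$ and $\operatorname{im}\mathfrak n=N$, after
a change of marking by $\Gamma'$. Thus
$\mathfrak n(x)=q(e_1,x)e_2-q(e_2,x)e_1$ for a basis $e_1,e_2$ of $N$.

{\bf Step 2.} Put $\tau=\log t/2\pi i$. By the nilpotent orbit theorem
\cite{Sch}, the classes of the symplectic forms can be written as
$\Omega_t=\exp(\tau\mathfrak n)\psi(t)$, with $\psi$ holomorphic and
non-zero at $0$. Then
\[
q(\Omega_t,\overline\Omega_t)=q(\psi,\overline\psi)
+2i\operatorname{Im}(\tau)\,q(\mathfrak n\psi,\overline\psi).
\]
The limit mixed Hodge structure is polarized (\cite{Sch}), so
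\[
q(\mathfrak n\psi,\overline\psi)
=2i\operatorname{Im}\big(q(e_1,\psi)\overline{q(e_2,\psi)}\big)
\]
is non-zero at $t=0$. Hence
$q(\Omega_t,\overline\Omega_t)\asymp|\log|t||$, and
$x\mapsto q(x,\psi(0))$ is a real isomorphism $N\to\C$.

Let $V_t=\langle\operatorname{Re}\Omega_t,\operatorname{Im}\Omega_t,h\rangle
\in\Gr^\circ$. Then $y(V_t)$ is the image of $\R h$. For $x\in N$,
\[
\|x\|_{V_t}^2=\frac{4|q(x,\Omega_t)|^2}{q(\Omega_t,\overline\Omega_t)}
=\frac{4|q(x,\psi(t))|^2}{q(\Omega_t,\overline\Omega_t)} .
\]
So $b(V_t)\to0$ and $\covol_{V_t}(N)\asymp|\log|t||^{-1}$. Finally,
$\int(\Omega_t\overline\Omega_t)^n\asymp|\log|t||^n$, and
Theorem \ref{LT} gives $\Delta(V_t)\asymp|\log|t||$. Thus $N$ is wide.
\end{proof}

\begin{remark}
If $b_2\geq7$, there is a rational isotropic plane $N$, by Meyer's
theorem. Take an irrational $\alpha\in N$. A very general positive
plane in $\alpha^\perp$ is the period of a complex structure of Picard
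rank zero, in which $\alpha$ or $-\alpha$ is nef. So non-rigid
irrational parabolic classes occur in every deformation type with
$b_2\geq7$. Theorem \ref{A} applies to all currents in these classes.
\end{remark}

\subsection{K3 surfaces}

\begin{proof}[Proof of Theorem \ref{B} (iv)]
The lattice $H^2(M,\Z)$ is even and unimodular. It is therefore the
orthogonal sum of $N_\Z^\perp/N_\Z$ and three hyperbolic planes, with
$N$ spanned by one isotropic vector from each plane. There are two even
unimodular definite lattices of rank 16, and
$O(H^2(M,\Z))=\pm\Gamma$. So there are exactly two $\Gamma$-orbits of
subspaces $N$, distinguished by $N_\Z^\perp/N_\Z$. By (iii), it
suffices to find one rigid example, and one non-rigid example with
lattice $E_8(-1)^{\oplus2}$. We use linear foliations on tori, as in
\cite[Subsection 1.2]{SSV} and \cite{FO}.

Let $A=\R^4/\Z^4$, with coordinates $x_1,\dots,x_4$. A non-zero
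decomposable constant 2-form $\theta$ is a semipositive $(1,1)$-form
for some linear complex structure compatible with the orientation. Let
$M$ be the Kummer surface of this torus. Write
$p:\widetilde A\to A$ for the blow-up of the 2-torsion points,
$\pi:\widetilde A\to M$ for the double cover, and $\iota=\pi_*p^*$. The
map $\iota$ is rational and doubles the intersection form. The class
$\iota(\theta)$ is parabolic, and its currents correspond bijectively
to the $(-1)$-invariant currents in $2[\theta]$.

First let $\theta$ be very general in
$\Lambda^2\langle dx_1,dx_2,dx_3\rangle$. The envelope of
$\iota(\theta)$ is isotropic of dimension 3. The leaves of
$\ker\theta$ are images of $\C$, and are dense in $A$. A
$\theta$-plurisubharmonic function is constant on each leaf, by
Liouville's theorem. It attains its maximum on a dense leaf and is
upper semicontinuous, so it is constant. Thus $\iota(\theta)$ is rigid.

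Now let $\theta=dx_1\wedge\ell$, with $\ell$ very general in
$\langle dx_2,dx_3,dx_4\rangle$. The envelope of $\iota(\theta)$ is the
isotropic subspace
$N=\iota(dx_1\wedge\langle dx_2,dx_3,dx_4\rangle)$. The form
$(1+\cos2\pi x_1)\theta$ is closed, semipositive, $(-1)$-invariant and
cohomologous to $\theta$. Thus $\iota(\theta)$ is not rigid.

It remains to compute $N_\Z^\perp/N_\Z$ in the second example. It
contains the classes of the 16 exceptional curves $E_a$,
$a\in A[2]\cong\mathbb F_2^4$. Let $\lambda$ be a primitive integral
linear form in $x_2,x_3,x_4$. Consider a fibre of
$(x_1,\lambda):A\to(\R/\Z)^2$ which meets $A[2]$, necessarily in an
affine plane $\Pi$. Its quotient by $\pm1$ gives the integral class
\[
\frac12\Big(\pm\iota(dx_1\wedge d\lambda)-\sum_{a\in\Pi}E_a\Big)
\in N_\Z^\perp ,
\]
as one sees by deforming the complex structure until the fibre is an
elliptic curve. So $N_\Z^\perp/N_\Z$ contains
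$\frac12\sum_{a\in\Pi}E_a$ for every affine plane $\Pi$ in either of
the hyperplanes $\{x_1=0\}$, $\{x_1=1/2\}$ of $A[2]$. The affine planes
of $\mathbb F_2^3$ generate the extended Hamming code, and the
corresponding overlattice of $A_1^{\oplus8}$ is $E_8$. Hence
$N_\Z^\perp/N_\Z$ contains $E_8(-1)^{\oplus2}$. Both lattices are
unimodular of rank 16, so they are equal.
\end{proof}

\begin{remark}
The two orbits correspond to two boundary strata of the moduli space of
K3 metrics. Along one the metrics collapse to an interval, and along
the other to a flat 3-torus modulo $\pm1$; see \cite{OO} and \cite{OT}.
This description is not used above.
\end{remark}

{\small
\begin{thebibliography}{BBGZ}

\bibitem[AV1]{AV1} E. Amerik, M. Verbitsky, {\em Rational curves on
hyperk\"ahler manifolds}, Int. Math. Res. Not. (2015), arXiv:1401.0479.

\bibitem[AV2]{AV2} E. Amerik, M. Verbitsky, {\em Teichm\"uller space
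for hyperk\"ahler and symplectic structures}, J. Geom. Phys. 97 (2015).

\bibitem[AV3]{AV3} E. Amerik, M. Verbitsky, {\em Collections of
parabolic orbits in homogeneous spaces, homogeneous dynamics and
hyperk\"ahler geometry}, arXiv:1604.03927.

\bibitem[BM]{BM} S. Bando, T. Mabuchi, {\em Uniqueness of Einstein
K\"ahler metrics modulo connected group actions}, Adv. Stud. Pure Math.
10 (1987).

\bibitem[BBGZ]{BBGZ} R. Berman, S. Boucksom, V. Guedj, A. Zeriahi,
{\em A variational approach to complex Monge-Amp\`ere equations},
Publ. Math. IH\'ES 117 (2013).

\bibitem[B1]{B1} A. Borel, {\em Introduction aux groupes
arithm\'etiques}, Hermann, 1969.

\bibitem[B2]{B2} A. Borel, {\em Some metric properties of arithmetic
quotients of symmetric spaces and an extension theorem},
J. Differential Geom. 6 (1972).

\bibitem[Bou]{Bou} S. Boucksom, {\em Divisorial Zariski decompositions
on compact complex manifolds}, Ann. Sci. ENS 37 (2004).

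\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun,
T. Peternell, {\em The pseudo-effective cone of a compact K\"ahler
manifold and varieties of negative Kodaira dimension},
J. Algebraic Geom. 22 (2013).

\bibitem[C]{C} S. Cantat, {\em Dynamique des automorphismes des
surfaces K3}, Acta Math. 187 (2001).

\bibitem[D]{D} J.-P. Demailly, {\em Regularization of closed positive
currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem[DP]{DP} J.-P. Demailly, M. P\u aun, {\em Numerical
characterization of the K\"ahler cone of a compact K\"ahler manifold},
Ann. of Math. 159 (2004).

\bibitem[DN]{DN} T.-C. Dinh, V.-A. Nguy\^en, {\em The mixed
Hodge-Riemann bilinear relations for compact K\"ahler manifolds},
GAFA 16 (2006).

\bibitem[EM]{EM} P. Engel, M. Mauri, {\em Hyperk\"ahler SYZ
conjecture}, arXiv:2610.12277.

\bibitem[FT]{FT} S. Filip, V. Tosatti, {\em Canonical currents and
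heights for K3 surfaces}, Camb. J. Math. 11 (2023).

\bibitem[FGS]{FGS} X. Fu, B. Guo, J. Song, {\em Geometric estimates for
complex Monge-Amp\`ere equations}, J. Reine Angew. Math. 765 (2020).

\bibitem[FO]{FO} X. Fu, Z. Ouyang, {\em Rigid and nonrigid isotropic
nef classes on K3 surfaces}, arXiv:2609.33632.

\bibitem[HLL]{HLL} A. H\"oring, V. Lazi\'c, C. Lehn, {\em Nonvanishing
results for K\"ahler varieties}, arXiv:2508.14634.

\bibitem[H]{H} D. Huybrechts, {\em Compact hyperk\"ahler manifolds:
basic results}, Invent. Math. 135 (1999); erratum, 152 (2003).

\bibitem[LT]{LT} Y. Li, V. Tosatti, {\em Diameter bounds for
degenerating Calabi-Yau metrics}, arXiv:2006.13068.

\bibitem[M]{M} D. Matsushita, {\em Equidimensionality of Lagrangian
fibrations on holomorphic symplectic manifolds}, Math. Res. Lett. 7
(2000).

\bibitem[OO]{OO} Y. Odaka, Y. Oshima, {\em Collapsing K3 surfaces,
tropical geometry and moduli compactifications of Satake,
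Morgan-Shalen type}, arXiv:1810.07685.

\bibitem[O]{O} OpenAI, {\em The strong hyperk\"ahler SYZ conjecture},
preprint, September 2026, github.com/openai/math.

\bibitem[OT]{OT} Z. Ouyang, G. Tian, {\em Compactification of metric
moduli space of K3 surfaces}, arXiv:2512.13315.

\bibitem[Sch]{Sch} W. Schmid, {\em Variation of Hodge structure: the
singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem[SSV]{SSV} N. Sibony, A. Soldatenkov, M. Verbitsky, {\em Rigid
currents on compact hyperk\"ahler manifolds}, arXiv:2303.11362.

\bibitem[So]{So} A. Soldatenkov, {\em Limit mixed Hodge structures of
hyperk\"ahler manifolds}, Mosc. Math. J. 20 (2020).

\bibitem[V1]{V1} M. Verbitsky, {\em Cohomology of compact hyperk\"ahler
manifolds and its applications}, GAFA 6 (1996).

\bibitem[V2]{V2} M. Verbitsky, {\em Parabolic nef currents on
hyperk\"ahler manifolds}, arXiv:0907.4217.

\bibitem[V3]{V3} M. Verbitsky, {\em Mapping class group and a global
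Torelli theorem for hyperk\"ahler manifolds}, Duke Math. J. 162 (2013);
erratum, 169 (2020).

\bibitem[Y]{Y} S.-T. Yau, {\em On the Ricci curvature of a compact
K\"ahler manifold and the complex Monge-Amp\`ere equation I},
Comm. Pure Appl. Math. 31 (1978).

\end{thebibliography}
}

\end{document}
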